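\documentclass[10pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{microtype}
\usepackage[a4paper,margin=30mm]{geometry}
\usepackage{mathtools,amssymb}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\eps}{\varepsilon}
\newcommand{\db}{\bar\partial}
\DeclareMathOperator{\Vol}{Vol}

\title[Local holomorphic sectional curvature pinching]
{Local holomorphic sectional curvature pinching,\\ volume growth and finiteness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study K\"ahler manifolds of dimension $n\ge2$ whose holomorphic sectional curvature is pinched at each point by an arbitrary constant $\lambda>0$. We prove that the compact ones with $\Vol\ge v\cdot\operatorname{diam}^{2n}$ fall into finitely many deformation classes and have uniform $C^\alpha$ holomorphic coordinates. The volume condition may be replaced by a diameter bound in terms of the K\"ahler class. We also prove that a complete noncompact one is flat if it has Euclidean volume growth, or faster than quadratic curvature decay, or a nonconstant holomorphic function of polynomial growth. No Ricci curvature bound is assumed.
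\end{abstract}

\maketitle

\section{Introduction and main results}\label{introduction}

\subsection{Background and motivation}
Throughout, $(M^n,g)$ is a connected K\"ahler manifold of complex dimension $n\ge2$, with K\"ahler form $\omega$. Denote by $H_{\min}(p)$ and $H_{\max}(p)$ the extreme values of the holomorphic sectional curvature $H$ at $p$. Given $0<\lambda\le1$, we call $g$ \emph{locally $\lambda$-pinched} if
\[
H_{\min}(p)\ge\lambda H_{\max}(p)\ge0\qquad\text{for every }p\in M .
\]
When $H>0$, this says that the local pinching constant $\lambda_M(g)$ is at least $\lambda$.

The global condition $\lambda\le H\le1$ has strong consequences, however small $\lambda$ is. A complete manifold satisfying it is compact \cite{Tsukamoto}, Klingenberg's argument bounds its injectivity radius from below, and Cheeger's theorem \cite{Cheeger} leaves finitely many diffeomorphism types in each dimension. Cao and Yang \cite{CY} proved a gap theorem in this setting for $\lambda$ near $1/2$. Local pinching does not compare the curvature at different points. For $\lambda=1$, Schur's lemma supplies the comparison. The basic question is how much of Schur's lemma survives for $\lambda<1$.

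The known classifications under local pinching require $\lambda$ to be large. Yang and Zheng \cite{YZ} treated $\lambda\ge1/2$, where the orthogonal bisectional curvature is nonnegative. Wang \cite{Wang} showed that the only compact surfaces with $\lambda_M(g)\ge1/9$ are $\CP^2$, $\CP^1\times\CP^1$ and $\FF_1$; here the Ricci curvature is positive. Neither positivity property follows from the pinching inequality when $\lambda$ is small, or when $\lambda<1/2$ is fixed and $n$ is large. There are many examples to account for: by Zhang's theorem \cite{Zhang}, every rational surface and every projective toric manifold has a metric with $\lambda_M(g)>0$.

On complete manifolds, one expects pointwise pinching to force compactness or flatness, as in the theorem of Chen and Zhu \cite{CZ}. For pinched Ricci curvature on K\"ahler manifolds, see the recent work of Liu--Ni \cite{LN} and Deng--Ji \cite{DJ}. There the Ricci curvature is nonnegative by hypothesis.

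\subsection{Main results}
Our results hold for every $n\ge2$ and every $\lambda>0$. An \emph{$\eps$-chart} is a holomorphic map $\varphi$ from an open subset of $\C^n$ to $M$, not necessarily injective, such that the matrix $G$ of $\varphi^*g$ satisfies $|G-I|\le\eps$ in operator norm. Write $B_r\subset\C^n$ for the ball of radius $r$ about $0$, and set
\[
\rho(p):=\sup\{r:\text{there is an $\eps$-chart }\varphi\colon B_r\to M\text{ with }\varphi(0)=p\}.
\]
This is the scale at which $M$ stops looking Euclidean at $p$. The first theorem bounds the size of $M$ in terms of the value of $\rho$ at any single point. We write $\nu(u,p)$ for the Lelong number of $u$ at $p$.

\begin{theorem}\label{main1}
There are positive constants $\eps,\delta,C$, depending only on $n$ and $\lambda$, with the following property. Let $(M^n,g)$ be complete, locally $\lambda$-pinched and not flat. Then $\rho(p)<\infty$ for every $p\in M$, and:
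\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*,itemsep=1pt]
\item If $M$ is compact, or has at most polynomial volume growth, then
\[
\Vol B_g(p,R)\le C\,R^{2n}\bigl(\rho(p)/R\bigr)^{n\delta}\qquad\text{for all }R\ge\rho(p).
\]
\item If $M$ is compact with diameter $D\ge\rho(p)$, then every $\omega$-plurisubharmonic function $u$ satisfies $\nu(u,p)\le C\,D^2(\rho(p)/D)^\delta$.
\item If $M$ is noncompact, every plurisubharmonic function $u\le o\bigl(d(p,\cdot)^\delta\bigr)$ is constant.
\end{enumerate}
\end{theorem}

For compact $M$, put $w(\omega):=\inf_{p}\sup_u\nu(u,p)$, where $u$ runs over the $\omega$-plurisubharmonic functions. This number depends only on the K\"ahler class. Read as lower bounds for $\rho$, parts (i) and (ii) give a finiteness theorem and a quantitative form of Schur's lemma.

\begin{theorem}\label{main2}
Fix $n\ge2$ and $\lambda,v>0$. Consider the compact K\"ahler manifolds $(M^n,g)$ with $H>0$ and $\lambda_M(g)\ge\lambda$ whose diameter $D$ satisfies
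\begin{equation}\label{size}
\Vol(M)\ge vD^{2n}\qquad\text{or}\qquad w(\omega)\ge vD^2 .
\end{equation}
There are positive constants $c,C,\alpha$, depending only on $n,\lambda,v$, such that:
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*,itemsep=1pt]
\item These manifolds belong to finitely many deformation classes. In particular, they have finitely many diffeomorphism types.
\item After scaling to $D=1$, each point is the center of an injective $\eps$-chart of radius $c$ with $\|G\|_{C^\alpha}\le C$. Every compact curve in $M$ then has area at least $c$.
\item There is a Hermitian metric $g'$ with $g/2\le g'\le2g$ whose Riemannian sectional curvature lies between $cD^{-2}$ and $CD^{-2}$ on every complex line at every point.
\end{enumerate}
\end{theorem}

In the noncompact case we obtain the following rigidity statement.

\begin{corollary}\label{flat}
Let $(M^n,g)$, $n\ge2$, be complete, noncompact and locally $\lambda$-pinched for some $\lambda>0$. Each of the following conditions implies that $g$ is flat:
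\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*,itemsep=1pt]
\item $0<\limsup_{R\to\infty}R^{-2n}\Vol B_g(p,R)<\infty$;
\item $d(p,x)^2H_{\max}(x)\to0$ as $x\to\infty$;
\item $M$ has a nonconstant holomorphic function of polynomial growth.
\end{enumerate}
\end{corollary}

\begin{remark}
Pinching cannot be weakened to $H>0$ in Theorem~\ref{main2}. With small fibers, Hitchin's metrics \cite{Hitchin} on all the surfaces $\FF_d$ satisfy $w(\omega)\ge vD^2$ for a single $v$, as one sees by pulling back potentials from the base. For $n=1$ the pinching condition says only that $H\ge0$, and a smoothed cone violates Corollary~\ref{flat}.

We have not been able to remove \eqref{size}, nor to prove that every complete nonflat locally pinched manifold is compact. By Theorem~\ref{main1}, a sequence of examples with unbounded topology would have to collapse.
\end{remark}

The proof starts from the second Bianchi identity. Under pinching, it compares the total curvature of parallel complex discs (Section~\ref{lines}). We deduce that the average curvature is at least $c\rho^{-2}$ around \emph{every} point (Section~\ref{scale}). Hence Hessian comparison in the complex radial direction improves by a fixed factor at all large scales, which gives the exponent $\delta$ (Section~\ref{proofs}).

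The radial comparison comes from Liu's three circle theorem \cite{Liu}. Volume bounds under a lower bound for $H$ are due to Datar--Seshadri \cite{DS} and Ge--Zhang \cite{GZ}, and the passage from one complex direction to volume through the Monge--Amp\`ere operator appears in \cite{GZ}. The function $\rho$ is modelled on the harmonic radius \cite{Anderson}. That a cone condition improves the regularity of solutions of a linear constraint is familiar from, for example, \cite{DPR}.

\section{Curvature along complex lines}\label{lines}

From now on all manifolds are complete and locally $\lambda$-pinched, and $\kappa:=H_{\max}$. Unless stated otherwise, $c$ and $C$ denote positive constants depending only on $n$ and $\lambda$. By polarization, $|R|\le C\kappa$. Lengths are normalized so that $G=I$ is the Euclidean metric. Euclidean balls are denoted by $B(z,r)$, and integrals in charts are taken with respect to Lebesgue measure.

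\subsection{Regularity of charts}
In an $\eps$-chart, consider a complex line with unit direction $v$, and write $\partial=\partial_v$. The formula $R_{i\bar jk\bar l}=-\partial_k\db_lG_{i\bar j}+G^{\bar qp}\partial_kG_{i\bar q}\db_lG_{p\bar j}$ gives
\begin{equation}\label{line-eq}
|\partial\db G|\le C(\kappa+|\partial G|^2),\qquad
-\partial\db G_{v\bar v}\ge c\kappa-C|\partial G|^2 .
\end{equation}
Only derivatives along the line occur here. For any other direction $u$, the K\"ahler condition $\partial_uG_{v\bar v}=\partial G_{u\bar v}$ yields the following form of the Bianchi identity:
\begin{equation}\label{bianchi}
\partial_u(\partial\db G_{v\bar v})=\partial(\partial\db G_{u\bar v}).
\end{equation}
Taking suprema over all affine complex lines $\ell$, define
\[
Q(z,r)=\sup_\ell\int_{\ell\cap B(z,r)}\kappa,\qquad
E(z,r)=\sup_\ell\int_{\ell\cap B(z,r)}|\partial G|^2 .
\]

\begin{lemma}\label{holder}
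There are $\eps_0,\alpha\in(0,1)$ such that every $\eps$-chart on $B_1$ with $\eps\le\eps_0$ satisfies
\[
Q(z,r)\le C\eps r^{2\alpha},\quad E(z,r)\le C\eps^2r^{2\alpha}\quad(|z|\le\tfrac34,\ r\le\tfrac1{20}),
\qquad\|G-I\|_{C^\alpha(B_{1/2})}\le C\eps .
\]
\end{lemma}

\begin{proof}
Let $\chi$ be a standard cutoff on a disc in a line. Test the second inequality of \eqref{line-eq} with $\chi^2$, and test $\partial\db G$ with $\chi^2(G-I)$. This gives
\[
\int\chi^2\kappa\le C\eps+C\int\chi^2|\partial G|^2,\qquad
\int\chi^2|\partial G|^2\le C\eps^2+C\eps\int\chi^2(\kappa+|\partial G|^2).
\]
For small $\eps$, it follows that $Q(z,\frac1{20})\le C\eps$ and $E(z,\frac1{20})\le C\eps^2$.

Put $N=Q+E/(L\eps)$, where $L$ is a large constant and $L\eps\le1$. We claim that $N(z,\sigma r)\le N(z,r)/2$ for a fixed $\sigma\le1/4$. Rescale to $z=0$, $r=1$, and abbreviate the values at $(0,1)$ by $Q,E,N$.

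On a line meeting $B_\sigma$, write $G=G_0+G_1$, where $G_0$ is harmonic on $\ell\cap B_1$ and $G_1$ vanishes on its boundary. Then $|G_1|\le C\eps$, so $\int|\nabla G_1|^2\le C\eps(Q+E)$ by \eqref{line-eq}. The interior estimate for $G_0$ now gives
\begin{equation}\label{E-decay}
E(0,\sigma)/(L\eps)\le C(\sigma^2+L^{-1}+\eps)N .
\end{equation}

Next let $m(s)=s^{2-2n}\int_{B_s}\kappa$. Since $n\ge2$, averaging over the lines through $0$ shows that
\[
\sum_{j\ge0}m(2^{-j})\le C\int_{B_1}\kappa\,|z|^{2-2n}\le CN .
\]
Given an integer $P\ge1$, choose $j<P$ with $m(2^{-j})\le CN/P$, and put $s=2^{-j-2}$. Let $\chi(t)$ equal $1$ for $|t|\le s$ and vanish for $|t|\ge2s$. For a unit vector $v$ and $y\perp v$ with $|y|\le2s$, set
\[
b(y)=-\int_\C\chi(t)\,\partial\db G_{v\bar v}(y+tv).
\]
By \eqref{line-eq}, $c\int\chi\kappa-CE\le b\le C\int\chi\kappa+CE$. By \eqref{bianchi} and one integration by parts, $|\nabla b|\le CN/s$. For $|y|\le s$ and $\tau<1$, compare $b(y)$ with its mean over the ball of radius $\tau s$ about $y$ in $v^\perp$. With $\sigma=2^{-P-2}$, we obtain
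\[
Q(0,\sigma)\le C\bigl(\tau^{2-2n}P^{-1}+\tau+L\eps\bigr)N .
\]
Choose $\tau$ small, $L$ and $P$ large, and then $\eps_0$ small. Together with \eqref{E-decay}, this proves the claim. Iteration gives the bounds for $Q$ and $E$. Morrey's Dirichlet growth theorem, applied on each line, gives the H\"older estimate.
\end{proof}

Consider $\eps_j$-charts with $\eps_j\to0$, into possibly different manifolds, whose domains exhaust an open set $\Omega$. By Lemma~\ref{holder}, after passing to a subsequence, $(G_j-I)/\eps_j\to h$ locally uniformly, and $\kappa_j/\eps_j$ converges weakly to a Radon measure $\mu\ge0$. Also $|\nabla G_j|^2/\eps_j\to0$ in $L^1_{\rm loc}$. Thus $|h|\le1$, and in the sense of distributions
\begin{equation}\label{linear}
\partial_kh_{i\bar j}=\partial_ih_{k\bar j},\qquad
\lambda\mu\le-\partial_v\db_vh_{v\bar v}\le\mu\quad(|v|=1),\qquad
|\partial_k\db_lh_{i\bar j}|\le C\mu .
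\end{equation}
We call $(h,\mu)$ a \emph{linear limit}.

\subsection{Comparison of parallel discs}

\begin{lemma}\label{linear-lemma}
Let $(h,\mu)$ be a linear limit on $\Omega$.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*,itemsep=1pt]
\item If $B(z,3r)\subset\Omega$, then $\mu(B(z,2r))\le C\mu(B(z,r))$.
\item If $\Omega=B_1$, $|\zeta|=1$ and $0<t\le1/2$, then
\[
m(t):=t^{2-2n}\mu\bigl(B((1-t)\zeta,t/2)\bigr)\le\frac{C\mu(B_{1/10})}{\log(1/t)} .
\]
\item If $\Omega$ is a half-space, then $\mu=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The conditions \eqref{linear} are preserved by mollification, so we may assume that $h$ and $\mu$ are smooth. Fix a unit vector $v$. Put $f=-\partial_v\db_vh_{v\bar v}$, which is comparable to $\mu$, and let
\[
q(z,r)=\int_{|\xi|<r}f(z+\xi v).
\]
As in \eqref{bianchi}, the derivative of $f$ in a real unit direction orthogonal to $\C v$ is the divergence, along the line, of a vector field bounded by $C\mu\le Af$. Here $A=A(n,\lambda)$. Translate a disc orthogonally to itself at unit speed while its radius shrinks at speed $A$. By the divergence theorem, the integral of $f$ does not increase. Hence
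\begin{equation}\label{cone}
q(z,r)\le q\bigl(z',r+A|z-z'|\bigr)\qquad(z-z'\perp v),
\end{equation}
provided that both discs lie in a convex subset of $\Omega$.

(i) Normalize to $z=0$, $r=1$, and let $s>0$ be small. Given $a$ with $\bigl||a|-1\bigr|\le s$, choose $v\perp a$ and put $a'=(1-3s)a/|a|$. For $y\perp v$ with $|y|<s$, we have $q(a+y,s)\le q(a'+y,(1+4A)s)$. The discs on the right lie in $B_1$ once $(1-2s)^2+(1+4A)^2s^2<1$. Integrating in $y$ gives $\mu(B(a,s))\le C\mu(B_1)$, and therefore $\mu(B_{1+s})\le C\mu(B_1)$. A bounded number of iterations proves (i).

Along chains of balls, (i) compares the masses of any two balls whose radii, mutual distance and distances to the boundary are comparable. We use this freely below.

(ii) By (i), we may assume that $t$ is small. Choose $v\perp\zeta$, and let $Z_R$ be the ball of radius $R/2$ about $(1-R)\zeta$ in $v^\perp$. Put $A'=2A+1$. If $t\le R\le c\sqrt t$, $z\in Z_t$ and $z'\in Z_R$, then $|z-z'|\le2R$. Thus \eqref{cone} gives
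\[
q(z,t)\le q(z',A'R),\qquad q(z'+2A'Rv,R)\le q(z+2A'Rv,A'R).
\]
For small $c$, all these discs lie in $B_1$, and those over $z'$ stay at distance at least $R/4$ from $\partial B_1$. Average the first inequality over $z$ and $z'$, average the second over $z'$, and use (i). We obtain
\[
m(t)\le Cm(R)\le C'q(z+2A'Rv,A'R)\qquad(z\in Z_t).
\]
For $R=3^jt$, the discs on the right are disjoint and lie in the disc of radius $\sqrt t/2$ about $z$. There are at least $c\log(1/t)$ of them, so
\[
m(t)\log(1/t)\le Cq(z,\sqrt t/2).
\]
Finally, fix a small $R_0$. For $t\le R_0^2$ and $z'\in Z_{R_0}$, \eqref{cone} gives $q(z,\sqrt t/2)\le q(z',A'R_0)$. The mean of the right side over $z'$ is at most $C\mu(B_{1/10})$.

(iii) On a complex line parallel to $\partial\Omega$, with direction $v$, the function $h_{v\bar v}$ is bounded and superharmonic. It is therefore constant, and $\mu=0$.
\end{proof}

\section{Curvature at the scale of a maximal chart}\label{scale}

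Assume that $\eps\le\eps_0$ and that $M$ is not flat. By the Arzel\`a--Ascoli theorem, the supremum defining $\rho(x)$ is attained by an $\eps$-chart, which we call \emph{maximal}. An $\eps$-chart defined on all of $\C^n$ would be a covering map, and Lemma~\ref{holder} at large scales would give $\kappa=0$. Hence $0<\rho<\infty$. Lifting short paths to a maximal chart shows that $\rho$ is $2$-Lipschitz.

We need a fact about changes of chart. Suppose that $\varphi(z)=\varphi'(z')$ and that $\varphi'$ is defined on $B(z',r)$. By lifting segments, the germ $T=\varphi'^{-1}\circ\varphi$ extends to any convex part of the domain of $\varphi$ that contains $z$ and lies in $B(z,r/2)$. Its differential is within $C\eps$ of the unitary group. If $\varphi$ is defined on all of $B(z,r/2)$, then
\begin{equation}\label{transition}
T(\zeta)=z'+U\bigl(\zeta-z+\eps X(\zeta)\bigr)\quad\text{on }B(z,r/8),
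\end{equation}
with $U$ unitary, $X$ holomorphic and $|X|\le Cr$. To see this, write $dT=U(I+S)$ with $S(z)=O(\eps)$. The mean value property gives $S=O(\sqrt\eps)$ on $B(z,r/4)$. Then $S+S^*=O(\eps)$ there, and the Borel--Carath\'eodory inequality gives $S=O(\eps)$ on $B(z,r/8)$.

\subsection{Smoothing}
Fix $0<\theta\le10^{-3}$. Let $\eta_s\ge0$ be a standard radial mollifier supported in $\overline{B}_s$, and let $\beta\ge0$ be a bump function supported in $B_{1/100}$. For each $y\in M$, choose an $\eps$-chart $\varphi_y$ of radius $\rho(y)/2$ centered at $y$, with metric matrix $G_y$. The choice can be made measurably, by recentering maximal charts at the points of a countable dense set. Define
\[
g'(x)=\frac1{W(x)}\int_M\sum_{z\in\varphi_y^{-1}(x)}
\frac{\beta(z/\rho(y))}{\rho(y)^{2n}}\,
(\varphi_y)_*\bigl[(G_y*\eta_{\theta\rho(y)})(z)\bigr]\,d\Vol(y),
\]
where $W(x)$ is the same integral without the last factor. This is a Hermitian metric on $M$. From here on, $\nabla$ applied to tensors, $\mathrm{Rm}$ and $K$ refer to the Levi-Civita connection, curvature tensor and sectional curvature of $g'$.

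\begin{lemma}\label{smoothing}
Take a maximal chart at $x$ and scale so that $\rho(x)=1$. On $B_{1/100}$,
\begin{equation}\label{smooth-formula}
g'(\zeta)=\int p_w(\zeta)\,(G*\eta_{s(w)})(\zeta)\,dw+O(\eps^{1+\alpha})
\end{equation}
in every $C^k$ norm, with error constants depending also on $k$ and $\theta$. Here $\theta/2\le s(w)\le2\theta$, $p_w\ge0$, $\int p_w\,dw=1$, and $\int\|p_w\|_{C^k}\,dw\le C_k$ with $C_k$ independent of $\theta$. In particular, on $M$,
\begin{equation}\label{bounded}
|g'-g|\le C_\theta\eps,\qquad
\rho^{k+2}|\nabla^k\mathrm{Rm}|+\rho^{k+1}|\nabla^{k+1}J|\le C_{k,\theta}\,\eps\quad(k\ge0).
\end{equation}
\end{lemma}

\begin{proof}
Call the maximal chart $\varphi$. Let $(y,z)$ contribute to $g'(\varphi(\zeta))$. Lift the image of the segment from $z$ to $0$ through $\varphi$, starting at $\zeta$. It ends at a point $w$ with $\varphi(w)=y$. Then $z=T_w(\zeta)$, where $T_w=\varphi_y^{-1}\circ\varphi$ is normalized by $T_w(w)=0$. This identifies the contributing pairs with points $w\in B_{1/20}$. Put $s(w)=\theta\rho(y)$. By the area formula,
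\[
g'=\int p_w\,T_w^*(G_y*\eta_{s(w)})\,dw,
\]
where $p_w$ is the normalization of $\beta(T_w/\rho(y))\rho(y)^{-2n}\det G(w)$. Cauchy's estimates give the bounds for $p_w$.

Radial mollification commutes with unitary motions, so by \eqref{transition} we may assume $T_w=\mathrm{id}+\eps X$. Write $(\mathcal LX)_{i\bar j}=\partial_iX^j+\overline{\partial_jX^i}$. By Lemma~\ref{holder},
\[
G=T_w^*G_y=G_y+\eps\mathcal LX+O(\eps^{1+\alpha})
\]
uniformly. The entries of $\mathcal LX$ are harmonic, so mollification fixes them. Hence, in $C^k$,
\[
G*\eta_s=G_y*\eta_s+\eps\mathcal LX+O(\eps^{1+\alpha})=T_w^*(G_y*\eta_s)+O(\eps^{1+\alpha}).
\]
This proves \eqref{smooth-formula}. It follows that $g'=I+O(\eps)$ in $C^k$, which gives \eqref{bounded}.
\end{proof}

\subsection{A lower bound for the curvature}
For a maximal chart $\varphi$ of radius $\rho$, set
\[
\mathfrak m(\varphi)=\rho^{2-2n}\int_{B_{\rho/10}}\kappa\circ\varphi .
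\]
In general, a maximal chart could be almost flat and be stopped by a small, highly curved region at its boundary. Pinching rules this out.

\begin{proposition}\label{lower}
There are $\gamma,\eps_1>0$ such that, for $\eps\le\eps_1$, every maximal chart satisfies $\mathfrak m(\varphi)>\gamma\eps$.
\end{proposition}

\begin{proof}
\emph{Step 1. There is $\tau\in(0,1/10)$ with the following property. Given $\gamma>0$, let $\eps$ be small enough. Suppose that $\varphi$ is maximal at $x$ with $\mathfrak m(\varphi)\le\gamma\eps$, and that a point $y$ in its image has $\rho(y)\le\tau\rho(x)$. Then every maximal chart $\varphi'$ at $y$ has $\mathfrak m(\varphi')\le\gamma\eps$.}

Suppose this fails for fixed $\tau,\gamma$ along a sequence $\eps\to0$, whose index we omit. Scale so that $\rho(x)=1$, and write $y=\varphi(z)$ and $t=\rho(y)\le\tau$. Then $1-|z|\le t$. The point $a=z-\frac t8\,z/|z|$ has distance $d\in[t/8,9t/8]$ from $\partial B_1$. The transition map to $\varphi'$ carries $B(a,t/20)$ onto a set containing a ball of radius $t/40$ in $B_{t/4}$. Since $\mathfrak m(\varphi')>\gamma\eps$, Lemma~\ref{linear-lemma}(i), applied to a linear limit of the rescaled charts $\varphi'$, gives along a subsequence
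\begin{equation}\label{transfer}
\liminf\ \eps^{-1}t^{2-2n}\int_{B(a,t/20)}\kappa\circ\varphi\ \ge\ c\gamma .
\end{equation}
If $t\to0$, dilate $\varphi$ about $a$ by $1/t$. The resulting linear limit lives on a half-space, and \eqref{transfer} contradicts Lemma~\ref{linear-lemma}(iii). Otherwise we may assume that $t$ and $d$ have positive limits. A linear limit of the charts $\varphi$ has $\mu(B_{1/10})\le\gamma$. Then \eqref{transfer} and Lemma~\ref{linear-lemma}(ii) give $c\gamma\le C\gamma/\log(1/2\tau)$. This is false for a small $\tau$ independent of $\gamma$.

\smallskip
\emph{Step 2. With this $\tau$, there is $\gamma>0$ such that, for small $\eps$, the image of every maximal chart at $x$ with $\mathfrak m(\varphi)\le\gamma\eps$ contains a point $y$ with $\rho(y)\le\tau\rho(x)$.}

Otherwise there is a sequence with $\eps\to0$, $\mathfrak m(\varphi)=o(\eps)$, $\rho(x)=1$, and $\rho>\tau$ on $\varphi(B_1)$. Since $\rho$ is $2$-Lipschitz, eventually $\rho\ge\tau/2$ on $B_g(x,1+\tau/5)$.

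We first construct a larger chart. Take $g'$ with $\theta=10^{-3}$, and pull $g'$ and $J$ back to $B_{1+\tau/6}$ by the exponential map of $g'$ at $x$. By \eqref{bounded}, both are within $O(\eps)$ of the standard structures in every $C^k$ norm. In particular, $|z|^2$ is strictly plurisubharmonic for $J$, and $\db_Jz^i=O(\eps)$. Apply H\"ormander's theorem \cite[Chapter~VIII]{Demailly} with the K\"ahler metric $dd^c|z|^2$, whose curvature is $O(\eps)$, and the weight $|z|^2$. It gives $f^i$ with $\db_Jf^i=\db_Jz^i$ and $\|f^i\|_{L^2}=O(\eps)$. By interior elliptic estimates, $f^i=O(\eps)$ in $C^1(B_{1+\tau/7})$. Inverting the holomorphic coordinates $z-f+f(0)$ produces an $\eps'$-chart $\psi$ on $B_{1+\tau/8}$, centered at $x$, with $\eps'=C\eps$.

Let $(h,\mu)$ be a linear limit of the charts $\psi$. Since $\mathfrak m(\varphi)=o(\eps)$, the measure $\mu$ vanishes near $0$. By Lemma~\ref{linear-lemma}(i), it vanishes on $B_{1+\tau/8}$. The entries of $h$ are therefore pluriharmonic, so $h_{i\bar j}=a_{ij}+\overline{a_{ji}}$ with $a_{ij}$ holomorphic. The first equation in \eqref{linear} gives $a_{ij}=\partial_iX^j$ for a holomorphic $X$ with $X(0)=0$. Thus $h=\mathcal LX$, and $\psi\circ(\mathrm{id}-\eps'X)$ is an $o(\eps)$-chart on $B_{1+\tau/10}$. This contradicts $\rho(x)=1$.

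\smallskip
\emph{Step 3.} Take $\gamma$ from Step 2, and take $\eps$ small enough for both steps. If some maximal chart had $\mathfrak m\le\gamma\eps$, the two steps would give an infinite sequence $x_k$ with $\rho(x_{k+1})\le\tau\rho(x_k)$ and $d(x_k,x_{k+1})\le2\rho(x_k)$. By completeness it converges, and $\rho$ vanishes at the limit. This is impossible.
\end{proof}

\begin{proposition}\label{positive}
One can fix $\theta$ and $\eps$, depending only on $n$ and $\lambda$, so that $g/2\le g'\le2g$ and the following holds. For every $x\in M$ there is a number $a(x)\ge c\rho(x)^{-2}$ with
\[
K(e,Je)\ge a(x)\ \text{ on }B_{g'}(x,\theta\rho(x)),\qquad
|\nabla J|(x)\le\frac{\theta\rho(x)a(x)}{32},\qquad
|\nabla J|^2(x)\le\frac{a(x)}2 .
\]
\end{proposition}

\begin{proof}
Fix $\theta$. Take any sequence of maximal charts with $\eps\to0$ and $\rho(x)=1$, and pass to a linear limit $(h,\mu)$. Put $\bar\mu=\theta^{-2n}\mu(B_\theta)$. By Proposition~\ref{lower} and Lemma~\ref{linear-lemma}(i), $\bar\mu\ge c_\theta>0$. By \eqref{smooth-formula}, in $C^2$,
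\[
g'=I+\eps h'+o(\eps),\qquad h'=\int p_w\,(h*\eta_{s(w)})\,dw .
\]
For a Hermitian perturbation, the linearized sectional curvature of the complex line through a unit vector $v$ is $-2\partial_v\db_vh'_{v\bar v}$. Moreover $|\nabla J|\le C|d\omega_{g'}|$, since $J$ is integrable.

We work on $B_{2\theta}$, with constants independent of $\theta$. By \eqref{linear} and Lemma~\ref{linear-lemma}(i), each $h*\eta_s$ is closed as a $(1,1)$-form and satisfies $-\partial_v\db_v(h*\eta_s)_{v\bar v}\ge c\bar\mu$.

It remains to estimate the terms in which a derivative falls on $p_w$. Since $\int p_w\,dw=1$, in these terms we may replace $h*\eta_s$ by $h*(\eta_s-\eta_\theta)$. The function $\eta_s-\eta_\theta$ is radial with integral zero, so it equals $\Delta\xi_s$ with $\xi_s$ supported in $\overline B_{2\theta}$. By scaling, $|\xi_s|\le C\theta^{2-2n}$ and $|\nabla\xi_s|\le C\theta^{1-2n}$. Since $|\Delta h|\le C\mu$, the function $h*(\eta_s-\eta_\theta)=\Delta h*\xi_s$ is bounded by $C\theta^2\bar\mu$, and its gradient by $C\theta\bar\mu$. Consequently
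\[
K(e,Je)\ge\eps\bigl((c-C\theta)\bar\mu-o(1)\bigr),\qquad
|\nabla J|\le\eps\bigl(C\theta^2\bar\mu+o(1)\bigr).
\]
If $\theta$ is a small enough constant, all the assertions hold far along the sequence, with $a=c\eps\bar\mu/2$. The sequence was arbitrary, so they hold for all small $\eps$. Fix one such $\eps\le\eps_1$.
\end{proof}

\section{Volume growth and finiteness}\label{proofs}

We keep the constants and the metric $g'$ of Proposition~\ref{positive}, and use the convention $d^cf=-df\circ J$. Fix $p\in M$, and put $r=d_{g'}(p,\cdot)$ and $r_0=\rho(p)/100$.

\begin{lemma}\label{barrier}
There is $\delta=\delta(n,\lambda)\in(0,1/2)$ with the following property. At each $x$ with $r(x)>r_0$ there are a $g'$-unit vector $e$ and a smooth function $F$ near $x$ such that $F\ge r^\delta$, $F(x)=r(x)^\delta$, and
\[
dd^cF(e,Je)\le-\delta^2r(x)^{\delta-2}.
\]
\end{lemma}

\begin{proof}
Let $\sigma\colon[0,l]\to M$ be a minimizing unit speed $g'$-geodesic from $p$ to $x$, and let $e=\dot\sigma(l)$. Extend the vectors at $x$ linearly to fields along $\sigma$ vanishing at $p$, so that $e$ and $Je$ extend to $(t/l)\dot\sigma$ and $(t/l)J\dot\sigma$. Exponentiating these fields gives a curve from $p$ to each point near $x$. Its length $\ell$ is a smooth upper support function for $r$ at $x$, with $d\ell(e)=1$, $d\ell(Je)=0$ and $\nabla^2\ell(e,e)=0$.

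Write $K(t)=K(\dot\sigma,J\dot\sigma)$ and $\mathcal I=\int_0^l(t/l)^2K(t)\,dt$. The second variation formula and the inequality $|\nabla J|^2\le K/2$ give $\nabla^2\ell(Je,Je)\le1/l-\mathcal I/2$. Therefore
\[
dd^c\ell(e,Je)\le\frac1l-\frac{\mathcal I}2+2|\nabla J|(x).
\]
Along $\sigma$ we have $\rho\le\rho(p)+4l\le104\,l$. In particular $\theta\rho(x)\le l/2$. The last segment of $\sigma$ of length $\theta\rho(x)$ shows that
\[
\mathcal I/4\ge\theta\rho(x)a(x)/16\ge2|\nabla J|(x).
\]
The bound $K\ge c\rho^{-2}$ shows that $\mathcal I/4\ge2\delta/l$ for a fixed $\delta>0$. Hence $dd^c\ell(e,Je)\le(1-2\delta)/l$, and $F=\ell^\delta$ has the required properties.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main1}]
We saw in Section~\ref{scale} that $\rho<\infty$.

(iii) Let $b>0$. The function $u-br^\delta$ tends to $-\infty$ at infinity. By Lemma~\ref{barrier}, it has no local maximum where $r>r_0$. Letting $b\to0$ gives $u\le\max_{r\le r_0}u$. Thus $u$ attains its maximum and is constant.

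For (i) and (ii), given $R>0$, put $\Psi(t)=16\,\delta^{-2}R^{2-\delta}t^\delta$. We have $\omega(e,Je)\le2$ for $g'$-unit vectors $e$. Lemma~\ref{barrier} therefore gives the following maximum principle:
\begin{equation}\label{max}
\text{if $u$ is $\omega$-plurisubharmonic, $u-\Psi(r)$ has no local maximum where $r_0<r\le2R$.}
\end{equation}
Write $\rho=\rho(p)$, and let $\varphi$ be a maximal chart at $p$.

(ii) Take $R=D$. By \eqref{max}, $u\le\max_{r\le r_0}u+\Psi(r)$ on $M$. Since $\{r\le r_0\}\subset\varphi(B_{\rho/50})$,
\[
\sup_{B_{\rho/10}}u\circ\varphi-\sup_{B_{\rho/50}}u\circ\varphi\le\Psi(\rho).
\]
The function $u\circ\varphi+C|z|^2$ is plurisubharmonic, so its supremum over $B_s$ is convex in $\log s$. Hence $\nu(u,p)\le C(\Psi(\rho)+\rho^2)\le CD^{2-\delta}\rho^\delta$.

(i) Let $R\ge\rho$ and $A=\Psi(2R)$. Let $u$ be the regularized upper envelope of all $\omega$-plurisubharmonic functions that are at most $0$ on $M$ and at most $-A$ on $\{r<2r_0\}$. Then $-A\le u\le0$, and $u=-A$ on $\{r<2r_0\}$. Write $\omega_u=\omega+dd^cu$. By balayage \cite{BT}, the measure $\omega_u^n$ vanishes on $\{u<0\}\cap\{r>2r_0\}$.

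The function $u+A-\Psi(r)$ is nonpositive where $r\le r_0$ and where $r=2R$. By \eqref{max},
\[
u\le-A+\Psi(r)\qquad\text{on }\{r\le2R\}.
\]
This has two consequences. First, $-u\ge(1-2^{-\delta})A$ on $\{r\le R\}$. Second, the oscillation of $u\circ\varphi$ on $B_{\rho/2}$ is at most $\Psi(\rho)$. Applying the Chern--Levine--Nirenberg inequality to $u\circ\varphi+C|z|^2$, we find
\begin{equation}\label{mass}
\int_M(-u)\,\omega_u^n\le A\int_{\{r\le2r_0\}}\omega_u^n\le CA\bigl(R^{2-\delta}\rho^\delta\bigr)^n .
\end{equation}
It now suffices to show that
\begin{equation}\label{energy}
\int_M(-u)\,\omega^n\le\int_M(-u)\,\omega_u^n .
\end{equation}
Indeed, \eqref{mass} and \eqref{energy} give $\Vol\{r\le R\}\le C(R^{2-\delta}\rho^\delta)^n$. Since $B_g(p,R)\subset\{r\le2R\}$, this estimate with $2R$ in place of $R$ proves (i).

Put $T_j=\omega_u^j\wedge\omega^{n-j}$ and $S=\omega_u^j\wedge\omega^{n-j-1}$. Let $\chi$ be a smooth compactly supported cutoff, and let $f=u+b$ with $b$ constant. Integration by parts and the Cauchy--Schwarz inequality give
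\begin{equation}\label{parts}
\int\chi^2f\,(T_{j+1}-T_j)
=-\int\bigl(\chi^2du+2\chi f\,d\chi\bigr)\wedge d^cu\wedge S
\le\int f^2|d\chi|^2\,T_j .
\end{equation}
If $M$ is compact, the choice $\chi=1$, $f=u$ proves \eqref{energy}.

Suppose that $M$ is noncompact with polynomial volume growth. Taking $f=u+2A$ shows, by induction on $j$, that the mass of $T_j$ on $B_g(p,L)$ grows at most polynomially in $L$. Let $e_j(L)=\int_{B_g(p,L)}(-u)T_j$. Taking $f=u$ in \eqref{parts} gives
\[
e_j(L)\le e_{j+1}(\infty)+4AL^{-2}e_j(2L).
\]
Iterate this at $L,2L,4L,\dots$. The remainder tends to zero by polynomial growth, so $e_j(L)\le(1-4AL^{-2})^{-1}e_{j+1}(\infty)$ for large $L$. Hence $e_j(\infty)\le e_{j+1}(\infty)$ for every $j<n$, which proves \eqref{energy}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main2}]
Scale so that $D=1$, and let constants depend also on $v$. If $\rho(p)\le1$, apply Theorem~\ref{main1}(i) with $R=2$, or Theorem~\ref{main1}(ii), according to which alternative in \eqref{size} holds. In both cases $\rho(p)\ge c$. Thus $\rho_*:=\min_M\rho\ge c$.

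We claim that the injectivity radius of $g'$ is at least $c\rho_*$. By \eqref{bounded}, the conjugate radius has such a bound. If the injectivity radius were smaller than the conjugate radius, it would be half the length of a closed geodesic $\sigma$. By Proposition~\ref{positive}, the second variation of $\sigma$ in the direction $J\dot\sigma$ is at most
\[
\int_\sigma\bigl(|\nabla J|^2-K(\dot\sigma,J\dot\sigma)\bigr)<0 .
\]
Klingenberg's argument \cite[Chapter~13, proof of Proposition~3.4]{doCarmo} shows that a closed geodesic realizing the injectivity radius in this situation has no variation through shorter closed curves. This proves the claim.

The injectivity radius is at most the diameter, so $\rho_*\le C$. Since $\rho$ is Lipschitz, $c\le\rho\le C$ on $M$. Part (iii) now follows from Proposition~\ref{positive} and \eqref{bounded}. The injectivity radius bound makes each maximal chart injective on a ball of fixed radius, and Lemma~\ref{holder} gives the H\"older estimate there. Lelong's area inequality in these charts bounds the area of curves from below. This proves (ii).

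For (i), take any sequence of such manifolds. By \eqref{bounded}, all covariant derivatives of $\mathrm{Rm}$ and $J$ are uniformly bounded. The diameters are bounded above and the injectivity radii below. By the Cheeger--Gromov compactness theorem, a subsequence can be identified with one compact manifold so that the complex structures converge smoothly to a complex structure $J_\infty$. By Kuranishi's theorem \cite{Kuranishi}, every complex structure close enough to $J_\infty$ is isomorphic to a small deformation of it. Hence the sequence cannot consist of pairwise deformation inequivalent manifolds.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{flat}]
Suppose that $g$ is not flat. Condition (i) contradicts Theorem~\ref{main1}(i). Condition (iii) contradicts Theorem~\ref{main1}(iii), applied to $\log|f|$. For (ii), let $d=d(p,x)$ be large, so that $\rho(x)\le3d$. A maximal chart at $x$ maps $B_{\rho(x)/10}$ into $\{d/2\le d(p,\cdot)\le2d\}$. By Proposition~\ref{lower}, this image contains a point with $\kappa\ge cd^{-2}$, contrary to (ii).
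\end{proof}

\begin{thebibliography}{99}

\bibitem{Anderson} M.~T. Anderson, \emph{Convergence and rigidity of manifolds under Ricci curvature bounds}, Invent. Math. \textbf{102} (1990), 429--445.

\bibitem{BT} E. Bedford and B.~A. Taylor, \emph{A new capacity for plurisubharmonic functions}, Acta Math. \textbf{149} (1982), 1--40.

\bibitem{CY} X. Cao and B. Yang, \emph{A note on the almost one half holomorphic pinching}, arXiv:1709.02527.

\bibitem{Cheeger} J. Cheeger, \emph{Finiteness theorems for Riemannian manifolds}, Amer. J. Math. \textbf{92} (1970), 61--74.

\bibitem{CZ} B.-L. Chen and X.-P. Zhu, \emph{Complete Riemannian manifolds with pointwise pinched curvature}, Invent. Math. \textbf{140} (2000), 423--452.

\bibitem{DS} V. Datar and H. Seshadri, \emph{Volume comparison and rigidity for positive holomorphic sectional curvature}, arXiv:2608.15850.

\bibitem{Demailly} J.-P. Demailly, \emph{Complex analytic and differential geometry}, online book, 2012.

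\bibitem{DJ} Y. Deng and R. Ji, \emph{Complete K\"ahler manifolds with pinched Ricci curvature}, arXiv:2610.40419.

\bibitem{DPR} G. De Philippis, L. Palmieri, and F. Rindler, \emph{Higher integrability for measures satisfying a PDE constraint}, Trans. Amer. Math. Soc. \textbf{377} (2024).

\bibitem{doCarmo} M.~P. do Carmo, \emph{Riemannian geometry}, Birkh\"auser, Boston, 1992.

\bibitem{GZ} J. Ge and S. Zhang, \emph{Volume comparison and rigidity for K\"ahler balls}, arXiv:2612.43689.

\bibitem{Hitchin} N. Hitchin, \emph{On the curvature of rational surfaces}, Proc. Sympos. Pure Math. \textbf{27}, Part 2, Amer. Math. Soc., 1975, 65--80.

\bibitem{Kuranishi} M. Kuranishi, \emph{New proof for the existence of locally complete families of complex structures}, Proc. Conf. Complex Analysis (Minneapolis, 1964), Springer, 1965, 142--154.

\bibitem{Liu} G. Liu, \emph{Three-circle theorem and dimension estimate for holomorphic functions on K\"ahler manifolds}, Duke Math. J. \textbf{165} (2016), 2899--2919.

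\bibitem{LN} G. Liu and L. Ni, \emph{Ricci pinching on complete K\"ahler manifolds}, arXiv:2610.16563.

\bibitem{Tsukamoto} Y. Tsukamoto, \emph{On K\"ahlerian manifolds with positive holomorphic sectional curvature}, Proc. Japan Acad. \textbf{33} (1957), 333--335.

\bibitem{Wang} X. Wang, \emph{Negative normal degree and holomorphic sectional curvature pinching}, arXiv:2611.12194.

\bibitem{YZ} B. Yang and F. Zheng, \emph{Hirzebruch manifolds and positive holomorphic sectional curvature}, Ann. Inst. Fourier (Grenoble) \textbf{69} (2019), 2589--2634.

\bibitem{Zhang} S. Zhang, \emph{Positive holomorphic sectional curvature on rational surfaces}, arXiv:2606.23333.

\end{thebibliography}

\end{document}
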